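\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{\textbf{Vertex Cover on Blown-up Hypergraphs:\\ the Aharoni--Zerbib conjecture and the Tur\'{a}n problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Aharoni and Zerbib placed Tuza's conjecture on triangles inside a general conjecture on covering the edges of a $t$-uniform hypergraph by $k$-sized subsets. It asserts that the largest ratio between the covering and packing numbers is attained when the packing number is $1$. We disprove it. The conjecture fails whenever $k_0\le k\le t-2$, for an absolute constant $k_0$, and it is off by a factor exponential in $\min(k,t-k)$. The case $k=t-1$, which contains Tuza's conjecture, remains open.

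\smallskip
On complete hypergraphs, the same covering question is the hypergraph Tur\'{a}n problem. For fixed $s=t-k$ and large $t$, Pikhurko's constructions exceed the counting lower bound by a factor of about $s\ln s$. We reduce this factor exponentially, to $\ln s+\ln\ln s+O(1)$. Our construction also refutes an extremal hypothesis of Cohen-Addad, Karthik and Lee.

\smallskip
Finally, we show that the factor $(\ln n)/2$ achieved by the greedy algorithm for set cover on simple set systems is asymptotically optimal unless $\textsf{NP}\subseteq\textsf{BPP}$. This answers a question of Guruswami and Sandeep.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $\tau(H)$ and $\nu(H)$ denote the vertex cover number and the matching number of a hypergraph $H$. If $H$ is $R$-uniform, then $\tau(H)\le R\cdot\nu(H)$, and a long line of work asks which structural assumptions improve the factor $R$. The best known question of this kind is Tuza's conjecture~\cite{Tuza90}: a graph with at most $\nu$ edge-disjoint triangles can be made triangle-free by deleting at most $2\nu$ edges.

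Aharoni and Zerbib~\cite{AZ20} proposed a general principle that would explain the factor $2$. For a $t$-uniform hypergraph $H$ and $1\le k<t$, the \emph{$k$-blown-up hypergraph} $H^{(k)}$ has the $k$-sized subsets of $V(H)$ as vertices, and it has an edge $\binom{e}{k}$ for every edge $e$ of $H$. Thus a vertex cover of $H^{(k)}$ is a family of $k$-sets such that every edge of $H$ contains one of them. A matching in $H^{(k)}$ is a family of edges of $H$ that pairwise share fewer than $k$ vertices. With $H$ ranging over nonempty $t$-uniform hypergraphs, define
\[
h(t,k)=\sup_H\frac{\tau(H^{(k)})}{\nu(H^{(k)})},\qquad
g(t,k)=\max\left\{\tau(H^{(k)}):\nu(H^{(k)})=1\right\}.
\]
Clearly $g(t,k)\le h(t,k)\le\binom tk$.

\begin{conjecture}[{\cite[Conjecture 1.4]{AZ20}}]
\label{conj:az}
For all $t$ and $k$, we have $h(t,k)=g(t,k)$.
\end{conjecture}

Aharoni and Zerbib proved that $g(t,t-1)=\lceil\frac{t+1}{2}\rceil$. The case $k=t-1$ of Conjecture~\ref{conj:az} is known as the generalized Tuza's conjecture, and the case $(t,k)=(3,2)$ implies Tuza's conjecture. Guruswami and Sandeep~\cite{GS25} gave evidence for Conjecture~\ref{conj:az} by rounding the vertex cover LP. Writing $\tau^*$ for the fractional vertex cover number, they showed that $\tau\le(\frac t2+o(t))\tau^*$ when $k=t-1$, and that $\tau\le\frac{t^2}{4}\tau^*$ when $k=2$.

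\subsection{Vertex cover vs.\ matching on blown-up hypergraphs}

Our first result is that Conjecture~\ref{conj:az} is false for almost all values of the parameters.

\begin{theorem}
\label{thm:az}
There is a constant $k_0$ such that $h(t,k)>g(t,k)$ whenever $k_0\le k\le t-2$. More precisely, the following hold for an absolute constant $C$.
\begin{enumerate}
\item For all $1\le k<t$, we have $h(t,k)\ge\frac12\binom tk$.
\item For all $1\le k<t$, we have $g(t,k)\le C\cdot2^{-\min(k,t-k)/300}\binom tk$.
\item For fixed $s\ge1$ and $t\to\infty$, we have $g(t,t-s)=(1+o(1))\binom ts\big/\binom{2s}{s}$.
\end{enumerate}
The conjecture also fails for small parameters: $g(10,8)\le19$, whereas $h(10,8)\ge22.5$.
\end{theorem}

Part 1 determines $h(t,k)$ within a factor of $2$. Parts 1 and 3 show what is special about Tuza's setting: the constants $\frac12$ and $1/\binom{2s}{s}$ agree only when $s=1$. We do not settle that case.

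For the lower bound, we give every $k$-set a random value and keep the $t$-sets whose $k$-subsets have large total value. The values form a small fractional cover. The hypergraph container theorem shows that an integral cover can do little better than to fix a threshold for each $k$-set before seeing the values. For the upper bounds, we take two edges with the smallest intersection. An edge that misses many vertices of this intersection must make up for them twice, once in each of the two edges. This surplus lets us cover it by a Tur\'{a}n system.

\subsection{The hypergraph Tur\'{a}n problem}

A \emph{Tur\'{a}n $(n,t,k)$-system} is a family of $k$-subsets of $[n]$ such that every $t$-subset contains a member of the family. In other words, it is a vertex cover of $H^{(k)}$ for the complete $t$-uniform hypergraph $H$. Let $T(n,t,k)$ be the smallest size of such a system. By averaging, $T(n,t,k)/\binom nk$ is nondecreasing in $n$, and we denote its limit by $D(t,k)$. Double counting gives $D(t,k)\ge1/\binom tk$. The ratio to this bound is
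\[
\mu_s(t)=\binom ts\cdot D(t,t-s).
\]

Frankl and R\"{o}dl~\cite{FR85} showed that $\mu_s(t)=O_s(\log t)$. Pikhurko~\cite{Pik25} proved that $\mu_s(t)$ is bounded for each fixed $s$, disproving a conjecture of de Caen. For large $s$ his bound is $\limsup_t\mu_s(t)\le(1+o(1))s\ln s$, and we know of no earlier bound of smaller order. We improve the dependence on $s$ exponentially.

\begin{theorem}
\label{thm:turan}
For every $s\ge2$,
\[
\limsup_{t\to\infty}\mu_s(t)\le\ln s+\ln\ln s+O(1),
\]
where the implied constant is absolute.
\end{theorem}

We now describe the idea. Pikhurko's recursion turns a family that covers all but an $s^{-\Theta(s)}$ fraction of the $t$-sets into a Tur\'{a}n system. To leave only an $\eta$ fraction uncovered, a uniformly random family needs density $\ln(1/\eta)/\binom ts$, and this is the source of the factor $s\ln s$. One would like to sample in two rounds and aim the second round at the $t$-sets missed by the first. After a uniformly random first round this is impossible, because every $(t-s)$-set lies in about the same number of missed $t$-sets.

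Our first round instead takes all the $(t-s)$-subsets of certain large random blocks of vertices. This covers almost as efficiently as a uniformly random family. However, a constant fraction of the $(t-s)$-sets now lie \emph{only} in missed $t$-sets, and a typical missed $t$-set contains many of them. Sampling the second round from these sets brings $\ln(1/\eta)$ down to about $\ln\ln(1/\eta)$.

Cohen-Addad, Karthik and Lee~\cite[Hypothesis 1.1]{CKL22} hypothesized that, as $n\to\infty$ and then $t\to\infty$, a family of $\binom{n}{t-1}/(t-1)$ sets of size $t-1$ covers at most a $1-1/e+o(1)$ fraction of the $t$-sets. Since $1-1/e<0.64$, the case $s=1$ of our construction refutes this.

\begin{corollary}
\label{cor:coverage}
For all large $t$, and all $n$ large in terms of $t$, there is a family of at most $\frac1t\binom{n}{t-1}$ subsets of $[n]$ of size $t-1$ that covers at least a $0.73$ fraction of the $t$-subsets.
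\end{corollary}

This statement concerns complete hypergraphs only. It does not contradict the Johnson Coverage Hypothesis, which is a separate hypothesis of the same paper.

\subsection{Set cover on simple set systems}

A set system is \emph{simple} if any two of its sets share at most one element. The hypergraphs $H^{(t-1)}$ are examples. Guruswami and Sandeep~\cite{GS25} proved that the greedy algorithm approximates set cover on simple systems with $n$ elements within a factor of $\frac{\ln n}{2}+1$, and they asked for the optimal factor. Kumar, Arya and Ramesh~\cite{KAR00} had ruled out a factor $o(\log n)$ unless $\textsf{NP}\subseteq\textsf{ZTIME}(n^{O(\log\log n)})$. We determine the threshold.

\begin{theorem}
\label{thm:simple}
For every $\epsilon>0$, set cover on simple set systems with $n$ elements cannot be approximated within a factor of $(\frac12-\epsilon)\ln n$ in polynomial time, unless $\textsf{NP}\subseteq\textsf{BPP}$.
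\end{theorem}

\subsection{Other related work}

The first nontrivial bound for Tuza's conjecture on all graphs is due to Haxell~\cite{Hax99}; see~\cite{Wang26b} for one of several recent improvements. Fractional versions of Tuza's conjecture and its generalizations are studied in~\cite{Kri95,AZ20,BMSSZ22,GS25,Wang26a}.

Our proofs use several earlier ideas. The values in the lower bound of Theorem~\ref{thm:az} are modeled on the gap instances of Aharoni, Holzman and Krivelevich~\cite{AHK96} for partite hypergraphs. Baron and Kahn~\cite{BK16} used a random construction to obtain dense graphs that are asymptotically tight for Tuza's conjecture. Balogh and Solymosi~\cite{B7S18} used containers to rule out small covers of randomly chosen instances. Arguing from two edges with small intersection appears in the fractional bounds of~\cite{AZ20}. Pikhurko's recursion is related to the recursion for covering codes in~\cite{KSV03}. The proof of Theorem~\ref{thm:simple} combines the partition systems of Feige~\cite{Fei98} and Moshkovitz~\cite{Mos15} with the random clouds used for vertex cover in~\cite{GS25}.

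\subsection{Open problems}

The main remaining question is whether $h(t,t-1)=\lceil\frac{t+1}{2}\rceil$. Our methods also leave Conjecture~\ref{conj:az} open for $k=2$. As a replacement for the conjecture, one may ask whether $h(t,k)=(\frac12+o(1))\binom tk$ as $t\to\infty$, uniformly for $2\le k<t$.

For the Tur\'{a}n problem, is $\limsup_t\mu_s(t)$ bounded by an absolute constant? We do not know how to add a third round to our construction.

\medskip\noindent\textbf{Organization of the paper.} Section~\ref{sec:prelims} collects notation and known tools. We prove Theorem~\ref{thm:az} in Section~\ref{sec:az}, Theorem~\ref{thm:turan} and Corollary~\ref{cor:coverage} in Section~\ref{sec:turan}, and Theorem~\ref{thm:simple} in Section~\ref{sec:simple}.

\section{Preliminaries}
\label{sec:prelims}

\paragraph{Notation.} We write $[n]=\{1,\dots,n\}$, and $\binom Sk$ for the family of $k$-subsets of $S$. A family of sets \emph{covers} a set $e$ if one of its members is contained in $e$. A fractional vertex cover is a nonnegative weighting of the vertices in which every edge has weight at least $1$. Its minimum total weight $\tau^*$ satisfies $\nu\le\tau^*\le\tau$.

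We use the standard Chernoff--Hoeffding bounds, which also hold for hypergeometric random variables~\cite{Hoe63}. The following form of the container theorem~\cite{BMS15,ST15} is obtained from~\cite[Corollary 3.6]{ST15} by letting its two parameters tend to $0$ slowly.

\begin{theorem}[Containers]
\label{thm:containers}
Fix $R\ge2$. Let $(G_N)$ be a sequence of $R$-uniform hypergraphs in which the maximum number of edges through a pair of vertices, divided by the average degree, tends to $0$. Then there is a family of $2^{o(|V(G_N)|)}$ subsets of $V(G_N)$, called containers, such that every independent set lies in a container and every container spans $o(|E(G_N)|)$ edges.
\end{theorem}

\begin{theorem}[R\"{o}dl~\cite{Rod85}]
\label{thm:rodl}
Fix $r\ge s\ge1$. As $v\to\infty$, there is a family of $(1+o(1))\binom vs/\binom rs$ subsets of $[v]$ of size $r$ such that every $s$-subset of $[v]$ lies in one of them.
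\end{theorem}

We also need a crude bound on Tur\'{a}n numbers that holds for all parameters.

\begin{lemma}
\label{lem:crude}
For all integers $v\ge a>b\ge0$,
\[
T(v,a,b)\le\min\left(1+v-b,\;5a^2\right)\cdot\binom vb\Big/\binom ab.
\]
\end{lemma}

\begin{proof}
Giving each $b$-set weight $1/\binom ab$ fractionally covers the $a$-sets, and each $b$-set lies in $\binom{v-b}{a-b}$ of them. The bound for the greedy algorithm~\cite{Lov75} therefore gives
\begin{equation}
\label{eq:greedy}
T(v,a,b)\le\left(1+\ln\binom{v-b}{a-b}\right)\binom vb\Big/\binom ab.
\end{equation}
This proves the bound with the factor $1+v-b$.

The bound with the factor $5a^2$ is trivial if $b\le1$, so assume that $b\ge2$, and let $q=8^a$. If $v\le q$, then the first factor in~\eqref{eq:greedy} is at most $1+a\ln q\le4a^2$. If $v>q$, fix an optimal Tur\'{a}n $(q,a,b)$-system, and color $[v]$ with $q$ colors independently and uniformly. Select every $b$-set that repeats a color or whose set of colors belongs to the system. The selected sets cover every $a$-set, whether or not that $a$-set repeats a color. Each $b$-set is selected with probability at most $a^2/q+4a^2/\binom ab\le5a^2/\binom ab$.
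\end{proof}

\section{Counterexamples to the Aharoni--Zerbib conjecture}
\label{sec:az}

We first bound $h(t,k)$ from below, and then bound $g(t,k)$ from above.

\subsection{Blown-up hypergraphs with large vertex cover}

The lower bound holds even with $\tau^*$ in place of $\nu$.

\begin{lemma}
\label{lem:lower}
For all $1\le k<t$ and $\epsilon>0$, there is a nonempty $t$-uniform hypergraph $H$ with
\[
\tau(H^{(k)})\ge\left(\frac12\binom tk-\epsilon\right)\tau^*(H^{(k)}).
\]
\end{lemma}

\begin{proof}
Let $R=\binom tk$, fix a positive integer $L$, and let $V=\binom{[N]}{k}$, where $N\to\infty$. Give each $f\in V$ an independent value $\lambda_f\in\{0,1,\dots,L\}$, where each positive value has probability $\frac{1}{LR}$. Let $H$ consist of the $t$-sets $e\subseteq[N]$ with
\[
\sum_{f\in\binom ek}\lambda_f\ge\frac{LR}{2}.
\]
The weights $2\lambda_f/(LR)$ form a fractional vertex cover of $H^{(k)}$. Hence, with high probability,
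\begin{equation}
\label{eq:frac}
\tau^*(H^{(k)})\le\left(\frac{L+1}{LR^2}+o(1)\right)|V|.
\end{equation}

To bound $\tau$, we define an $R$-uniform hypergraph $G$ on $V\times\{0,\dots,L\}$ that does not depend on $\lambda$. For every $t$-set $e$, and every choice of values $(j_f)_{f\in\binom ek}$ with sum at least $LR/2$, it has the edge $\{(f,j_f):f\in\binom ek\}$. This hypergraph has $\Theta(N^t)$ edges and average degree $\Theta(N^{t-k})$. Two distinct $k$-sets span at least $k+1$ points, so each pair of vertices lies in $O(N^{t-k-1})$ edges. Thus Theorem~\ref{thm:containers} applies.

For a container $K$, let $\theta_K(f)$ be the largest $j$ with $(f,j)\in K$, and set $\theta_K(f)=-1$ if there is none. Let $p_K(f)=\Pr[\lambda_f>\theta_K(f)]$. This is $1$ if $\theta_K(f)=-1$, and it is $(L-\theta_K(f))/(LR)$ otherwise. Suppose that a $t$-set $e$ satisfies
\[
\sum_{f\in\binom ek}p_K(f)<\frac12.
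\]
Then the thresholds $\theta_K(f)$ on $\binom ek$ are nonnegative, and their sum exceeds $LR/2$. They therefore give an edge of $G$ inside $K$, so there are only $o(N^t)$ such sets $e$. Averaging over all $t$-sets, we obtain
\[
\sum_{f\in V}p_K(f)\ge\left(\frac{1}{2R}-o(1)\right)|V|.
\]
By Hoeffding's inequality and a union bound over the $2^{o(|V|)}$ containers, with high probability every container $K$ satisfies
\begin{equation}
\label{eq:above}
\left|\{f\in V:\lambda_f>\theta_K(f)\}\right|\ge\left(\frac{1}{2R}-o(1)\right)|V|.
\end{equation}

Now let $S$ be any vertex cover of $H^{(k)}$. The set $\{(f,\lambda_f):f\notin S\}$ is independent in $G$, so it lies in some container $K$. Consequently $S$ contains every $f$ with $\lambda_f>\theta_K(f)$. By~\eqref{eq:frac} and~\eqref{eq:above}, the ratio $\tau/\tau^*$ is at least $\frac R2\cdot\frac{L}{L+1}-o(1)$. It remains to take $L$ and then $N$ large.
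\end{proof}

\subsection{Small vertex covers when the matching number is one}

Throughout this subsection, $H$ is a $t$-uniform hypergraph with $\nu(H^{(k)})=1$. This means that any two edges share at least $k$ vertices. Let $s=t-k$ and $u=\min(k,s)$. Choose edges $e_1,e_2$, possibly equal, whose intersection $I$ is as small as possible. Write
\[
|I|=k+\delta,\qquad P=e_1\setminus I,\qquad Q=e_2\setminus I,\qquad d=|P|=|Q|=s-\delta.
\]

The \emph{type} of an edge $e$ is $j=\max(0,k-|e\cap I|)$. An edge of type $j$ has at least $j$ vertices in each of $P$ and $Q$. In particular, $j\le\min(k,d)\le u$. Let
\[
w_j=\binom{k+\delta}{k-j}\binom dj.
\]
If $X$ denotes the number of vertices of $P$ in a uniformly random $k$-subset of $e_1$, then $w_j=\binom tk\Pr[X=j]$. We have three ways to cover the edges of a given type.

\begin{lemma}
\label{lem:types}
The edges of type $j$ can be covered by a family of $k$-sets of size at most
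\begin{enumerate}
\item $w_j$, for every $j$;
\item $20u^2\,2^{-\lfloor j/25\rfloor}w_j$, if $1\le j\le0.9d$;
\item $12u^2\,2^{-0.8d}w_j$, if $j>0.9d$, $2j\le k$ and $\delta\le u$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first bound, take all $k$-subsets of $e_1$ with exactly $j$ vertices in $P$.

For the second, take the union of each $(k-j)$-subset of $I$ with each member of a Tur\'{a}n $(2d,2j,j)$-system on $P\cup Q$. By Lemma~\ref{lem:crude}, the number of sets is at most
\[
20j^2\binom{k+\delta}{k-j}\frac{\binom{2d}{j}}{\binom{2j}{j}}
=20j^2w_j\prod_{i=0}^{j-1}\left(\frac{2d-i}{d-i}\cdot\frac{j-i}{2j-i}\right).
\]
Every factor of the product is at most $1$, since $j\le d$. As $j\le0.9d$, we also have $\frac{2d-i}{d-i}\le11$. Each of the $\lfloor j/25\rfloor$ factors with $i\ge0.96j$ is therefore at most $11\cdot0.04<\frac12$.

For the third, take the union of each $2j$-subset of $P\cup Q$ with each member of a Tur\'{a}n $(k+\delta,k-j,k-2j)$-system on $I$. By Lemma~\ref{lem:crude} and the identity $\binom vb/\binom ab=\binom va/\binom{v-b}{a-b}$, the number of sets is at most
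\[
\binom{2d}{2j}(1+\delta+2j)\frac{\binom{k+\delta}{k-j}}{\binom{\delta+2j}{j}}
\le4u\,w_j\frac{\binom{2d}{2j}}{\binom{2j}{j}}.
\]
Since $j>0.9d$ and the binary entropy of $0.1$ is less than $\frac12$, we have $\binom{2d}{2j}\le2^d$. Moreover, $\binom{2j}{j}\ge4^j/(2j+1)\ge2^{1.8d}/(3u)$. The bound follows.
\end{proof}

\begin{lemma}
\label{lem:exponential}
We have $\tau(H^{(k)})\le O(u^2)\cdot2^{-u/200}\binom tk$, with an absolute implied constant.
\end{lemma}

\begin{proof}
We consider two cases.
\begin{enumerate}
\item Suppose that $\delta\ge u/2$, and let $\delta'=\lceil u/2\rceil$. Every edge has at least $k+\delta'$ vertices in $e_1$, so $\tau(H^{(k)})\le T(t,k+\delta',k)$. The first factor in Lemma~\ref{lem:crude} is at most $\min(1+s,20k^2)\le20u^2$. As $\binom{k+\delta'}{k}\ge2^{\delta'}$, we obtain $\tau(H^{(k)})\le20u^2\,2^{-u/2}\binom tk$.

\item Suppose that $\delta<u/2$. Then $d>s/2\ge u/2$, and $\E X=kd/t\ge u/4$. We divide the types into four ranges and use Lemma~\ref{lem:types}.
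\begin{itemize}
\item For $j\le u/8$, the first bound has total cost $\binom tk\Pr[X\le u/8]\le e^{-u/32}\binom tk$.
\item For $u/8<j\le0.9d$, the second bound has total cost at most $40u^2\,2^{-u/200}\binom tk$.
\item For $j>0.9d$ and $2j\le k$, the third bound has total cost at most $12u^2\,2^{-0.4u}\binom tk$.
\item If some type has $j>0.9d$ and $2j>k$, then $k<2s$, and hence $\E X<2d/3$. View $X$ as a hypergeometric variable with sample size $d$. The first bound covers all such types at total cost at most $\binom tk\Pr[X\ge\E X+0.2d]\le e^{-0.08d}\binom tk\le e^{-0.04u}\binom tk$.
\end{itemize}
Adding these four costs completes the proof.\qedhere
\end{enumerate}
\end{proof}

\begin{lemma}
\label{lem:fixed}
For fixed $s$ and $t\to\infty$, we have $g(t,t-s)=(1+o(1))\binom ts/\binom{2s}{s}$.
\end{lemma}

\begin{proof}
For the lower bound, take the complete $t$-uniform hypergraph on $t+s$ vertices. Any two of its $\binom{t+s}{s}$ edges share at least $t-s$ vertices, and each $(t-s)$-set lies in $\binom{2s}{s}$ edges.

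For the upper bound, suppose first that $d<s$. Every edge contains a $(t-d)$-subset of $e_1$. Picking one $k$-set inside each such subset gives a cover of size at most $\binom td=O(t^{s-1})$.

Now suppose that $d=s$, so that $|I|=k$. The types $j<s$ have total cost at most $\sum_{j<s}w_j=O(t^{s-1})$. An edge of type $s$ is the union of $P\cup Q$ with all but $s$ vertices of $I$. Apply Theorem~\ref{thm:rodl} on $I$ with $r=2s$. For each of the resulting sets $B$, take the $k$-set $(I\setminus B)\cup P\cup Q$. These $(1+o(1))\binom ks/\binom{2s}{s}$ sets cover all edges of type $s$.
\end{proof}

\begin{lemma}
\label{lem:small}
We have $g(10,8)\le19$.
\end{lemma}

\begin{proof}
If $d\le1$, every edge contains one of the ten $9$-subsets of $e_1$, so ten sets suffice. Suppose that $d=2$, so that $|I|=8$. Split $I$ into sets $I_1,I_2$ of size $4$. Partition the complete bipartite graph between $I_1$ and $I_2$ into four perfect matchings $M_{pq}$, indexed by $(p,q)\in P\times Q$. Take the three sets
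\[
I,\qquad I_1\cup P\cup Q,\qquad I_2\cup P\cup Q,
\]
together with the sixteen sets $(I\setminus\{x,y\})\cup\{p,q\}$ for which $xy\in M_{pq}$.

An edge of type $0$ contains $I$. An edge of type $1$ contains some $p\in P$, some $q\in Q$, and all of $I$ except one vertex $x$. It is covered using the edge of $M_{pq}$ at $x$. An edge of type $2$ contains $P\cup Q$ and misses two vertices $x,y$ of $I$. If $x$ and $y$ lie in the same half of $I$, the edge contains the other half. Otherwise, $xy$ belongs to some $M_{pq}$. The edge is covered in both cases.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:az}}

Part 1 follows from Lemma~\ref{lem:lower}, as $\nu\le\tau^*$. Parts 2 and 3 follow from Lemmas~\ref{lem:exponential} and~\ref{lem:fixed}. The claim for $(10,8)$ follows from part 1 and Lemma~\ref{lem:small}.

Choose $u_0$ with $C\cdot2^{-u_0/300}<\frac12$. By parts 1 and 2, we have $g(t,k)<h(t,k)$ when both $k$ and $t-k$ are at least $u_0$. For each of the finitely many values $2\le t-k<u_0$, parts 1 and 3 give the same conclusion for all large $k$, since $\binom{2s}{s}\ge6$ for $s\ge2$. This proves the existence of $k_0$.\qed

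\section{Tur\'{a}n systems from two rounds of sampling}
\label{sec:turan}

In this section, $o(1)$ denotes a quantity that tends to $0$ as $t\to\infty$, uniformly in $n$, with all other parameters fixed. The same convention applies to $O(\cdot)$, except in the final bound in terms of $s$.

\subsection{Covering almost all the $t$-sets}

\begin{lemma}
\label{lem:two-rounds}
Fix an integer $s\ge1$ and reals $a,b>0$ and $0<\epsilon<1$. For all large $t$ and all $n\ge t$, there is a random family $\cF\subseteq\binom{[n]}{t-s}$ such that every $(t-s)$-set $f$ and every $t$-set $A$ satisfy
\[
\Pr[f\in\cF]\le\frac{a(1-\epsilon)^{-s}+be^{-a}+o(1)}{\binom ts},\qquad
\Pr[\cF\text{ does not cover }A]\le e^{-a-b}+o(1).
\]
\end{lemma}

\begin{proof}
Let $R=\binom ts$ and $x=(1-\epsilon)/\epsilon$. Define $\Lambda$ by $\Lambda\epsilon^tx^s=a/R$. Give each subset $B\subseteq[n]$ the mass
\[
m(B)=\Lambda\,\epsilon^{|B|}(1-\epsilon)^{n-|B|},
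\]
and extend $m$ additively to families of subsets. For any sets $Y\subseteq S\subseteq[n]$,
\begin{equation}
\label{eq:mass}
m\left(\{B:S\setminus B=Y\}\right)=\Lambda\epsilon^{|S|}x^{|Y|}=\frac aR\,\epsilon^{|S|-t}x^{|Y|-s}.
\end{equation}
Declare each $B\subseteq[n]$ to be a \emph{block}, independently, with probability $1-e^{-m(B)}$. A family of total mass $M$ then contains no block with probability $e^{-M}$.

\paragraph{The first round.} Let $\cF_1$ consist of the $(t-s)$-sets that lie in some block. By~\eqref{eq:mass} with $Y=\emptyset$,
\begin{equation}
\label{eq:first}
\Pr[f\in\cF_1]\le\frac aR(\epsilon x)^{-s}=\frac{a(1-\epsilon)^{-s}}{R}.
\end{equation}
For a set $S$, let $\cN(S)=\{B:|S\setminus B|\le s\}$. Call $S$ \emph{clear} if $\cN(S)$ contains no block. A $t$-set is missed by $\cF_1$ exactly when it is clear. Also, $f\subseteq A$ implies $\cN(A)\subseteq\cN(f)$, so every superset of a clear set is clear.

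We sum~\eqref{eq:mass} over the sets $Y$ with $|Y|\le s$. The terms with $|Y|<s$ contribute $O(1/t)$. For $|A|=t$ and $|f|=t-s$, this gives
\begin{equation}
\label{eq:near}
m(\cN(A))=a+o(1),\qquad m(\cN(f))=a\epsilon^{-s}+o(1).
\end{equation}

\paragraph{A missed set contains many clear subsets.} Let $\sigma=\exp(a-a\epsilon^{-s})$, which is a positive constant. Fix a $t$-set $A$, and let $Z$ be the fraction of its $R$ subsets of size $t-s$ that are clear. We claim that, conditioned on $A$ being clear, $Z$ converges to $\sigma$ in probability.

By~\eqref{eq:near}, every $(t-s)$-subset $f$ of $A$ satisfies
\[
\Pr[f\text{ is clear}\mid A\text{ is clear}]=e^{m(\cN(A))-m(\cN(f))}=\sigma+o(1).
\]
Next, consider $f=A\setminus W$ and $f'=A\setminus W'$, where $W$ and $W'$ are disjoint $s$-subsets of $A$. Suppose that $B$ belongs to $\cN(f)\cap\cN(f')$ but not to $\cN(A)$, and let $Y=A\setminus B$. Then
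\[
|Y|>s,\qquad|Y\setminus W|\le s,\qquad|Y\setminus W'|\le s.
\]
The first two inequalities show that $Y$ meets $W$ and that $|Y|\le2s$. As $W$ and $W'$ are disjoint, the third then gives $|Y\setminus(W\cup W')|\le s-1$. There are thus $O(t^{s-1})$ choices for $Y$, and each has mass $O(1/R)$ by~\eqref{eq:mass}. Hence $m(\cN(f)\cap\cN(f'))=a+o(1)$, and so $m(\cN(f)\cup\cN(f'))=2a\epsilon^{-s}-a+o(1)$. It follows that
\[
\Pr[f\text{ and }f'\text{ are clear}\mid A\text{ is clear}]=\sigma^2+o(1).
\]
All but an $O(1/t)$ fraction of the pairs $(W,W')$ are disjoint. Conditioned on $A$ being clear, $Z$ therefore has mean $\sigma+o(1)$ and variance $o(1)$. This proves the claim.

\paragraph{The second round.} Given the blocks, put each clear $(t-s)$-set into $\cF_2$ independently with probability $b/(\sigma R)$, which is at most $1$ for large $t$. Let $\cF=\cF_1\cup\cF_2$. By~\eqref{eq:near},
\[
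\Pr[f\in\cF_2]=\frac{b}{\sigma R}\,e^{-m(\cN(f))}=\frac{be^{-a}+o(1)}{R}.
\]
Together with~\eqref{eq:first}, this proves the first assertion. For the second, the claim gives
\[
\Pr[\cF\text{ does not cover }A]\le\Pr[A\text{ is clear}]\cdot\E\left[e^{-bZ/\sigma}\;\middle|\;A\text{ is clear}\right]=e^{-a-b}+o(1).\qedhere
\]
\end{proof}

\subsection{Completing the cover and proof of Theorem~\ref{thm:turan}}

The next lemma is Pikhurko's recursion~\cite{Pik25}, stated for an arbitrary random family.

\begin{lemma}
\label{lem:recursion}
Let $t',\ell>s$. Suppose that for every large $n$, there is a random family $\cF\subseteq\binom{[n]}{t'-s}$ that contains each $(t'-s)$-set with probability at most $p$ and fails to cover each $t'$-set with probability at most $\eta$. Then
\[
D(t'+\ell,\,t'+\ell-s)\le p+\eta\cdot D(\ell,\ell-s).
\]
\end{lemma}

\begin{proof}
Let $\mathcal{G}$ be an optimal Tur\'{a}n $(n,\ell,\ell-s)$-system, permuted uniformly at random and independently of $\cF$. Select a set of size $t'+\ell-s$ if one of the following holds:
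\begin{enumerate}
\item its $t'-s$ smallest elements form a member of $\cF$;
\item its $t'$ smallest elements form a set that $\cF$ does not cover, and its other $\ell-s$ elements form a member of $\mathcal{G}$.
\end{enumerate}
Each set is selected with probability at most $p+\eta\cdot D(\ell,\ell-s)$.

Write a $(t'+\ell)$-set as $A\cup A'$, where $A$ consists of its $t'$ smallest elements and $A'$ of the rest. If $A$ contains some $f\in\cF$, then $f\cup A'$ is selected by the first rule. Otherwise, take a member $f'\subseteq A'$ of $\mathcal{G}$. Then $A\cup f'$ is selected by the second rule. The selected sets thus always form a Tur\'{a}n system, and some outcome has at most the expected size.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:turan}]
Set
\[
\epsilon=\gamma=s^{-2},\qquad b=(2s+1)\ln s,\qquad a=\ln b.
\]
Then $be^{-a}=1$ and $e^{-a-b}\gamma^{-s}\le1/s$. By Bernoulli's inequality, $(1-s^{-2})^{-s}\le(1-1/s)^{-1}$.

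Let $\ell=\lfloor\gamma t\rfloor$ and $t'=t-\ell$. Then
\[
\binom ts\Big/\binom{t'}{s}=(1-\gamma)^{-s}+o(1),\qquad\binom ts\Big/\binom{\ell}{s}=\gamma^{-s}+o(1).
\]
Applying Lemma~\ref{lem:two-rounds} with $t'$ in place of $t$, and then Lemma~\ref{lem:recursion}, we obtain
\[
\mu_s(t)\le\frac{a+1}{(1-1/s)^2}+o(1)+\left(\frac1s+o(1)\right)\mu_s(\lfloor\gamma t\rfloor).
\]
For large $t$, the coefficient of the last term is at most $\frac34$. Induction on $t$ then shows that $\mu_s(t)$ is bounded. Taking upper limits,
\[
\limsup_{t\to\infty}\mu_s(t)\le\frac{1+\ln\left((2s+1)\ln s\right)}{(1-1/s)^3}=\ln s+\ln\ln s+O(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:coverage}]
Apply Lemma~\ref{lem:two-rounds} with $t-1$ in place of $t$, and with $s=1$, $a=0.5$, $b=0.82$ and $\epsilon=0.001$. For these values,
\[
\frac{a}{1-\epsilon}+be^{-a}<0.998,\qquad e^{-a-b}<0.268.
\]
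Take an independent copy $\cF_z$ of the random family for each $z\in[n]$. Select a $(t-1)$-set $f$ with largest element $z$ if $f\setminus\{z\}\in\cF_z$. Call a $t$-set $A$ with largest element $z$ \emph{good} if $\cF_z$ covers $A\setminus\{z\}$. Every good set contains a selected set.

For large $t$, the expected fraction of selected sets is less than $0.999/t$, and the expected fraction of good sets exceeds $0.731$. Each fraction is a weighted average of independent $[0,1]$-valued variables indexed by $z$, with weights at most $t/n$. By Chebyshev's inequality, both fractions concentrate around their means as $n\to\infty$.
\end{proof}

\section{Set cover on simple set systems}
\label{sec:simple}

A \emph{projection game} consists of a bipartite multigraph, an alphabet $\Sigma$, and a partial map $\pi_e:\Sigma\to\Sigma$ for every edge $e$. A labeling of the vertices satisfies $e$ if $\pi_e$ maps the label of its left endpoint to the label of its right endpoint. The \emph{value} of the game is the largest fraction of edges satisfied by a labeling.

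\begin{theorem}[Dinur and Steurer~\cite{DS14}]
\label{thm:ds}
For every $c>0$, given a projection game of size $N$ with alphabet size at most $N$, it is NP-hard to decide whether its value is $1$ or at most $(\log N)^{-c}$.
\end{theorem}

We prove Theorem~\ref{thm:simple} by a randomized reduction from Theorem~\ref{thm:ds} with $c=3$. Let $m\le N$ be the number of edges of the game. Fix $0<\delta<\frac12$, and set
\[
q=\lceil1/\delta\rceil,\qquad n=N^{\lceil8/\delta\rceil},\qquad B=\left\lceil\frac{2q|\Sigma|\sqrt n}{\delta}\right\rceil,\qquad\Gamma=(1-\delta)^4\,\frac{\ln n}{2}.
\]
For every left vertex $v$ and label $a$, create a \emph{cloud} of $B\deg(v)$ sets, all initially empty. Then run the following trial $n$ times.
\begin{enumerate}
\item Choose a right vertex $w$ with probability proportional to its degree. Choose edges $e_1,\dots,e_q$ at $w$ independently and uniformly, and let $v_i$ be the left endpoint of $e_i$.
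\item Choose a uniformly random function $\phi:\Sigma\to[q]$. Call a pair $(v,a)$ \emph{active} if $v=v_i$ and $\phi(\pi_{e_i}(a))=i$ for some $i$.
\item Choose one set, independently and uniformly, from the cloud of each active pair. If the chosen sets are currently pairwise disjoint, create a new element and add it to all of them.
\end{enumerate}
The last step keeps the system simple, and there are at most $n$ elements.

\paragraph{Completeness.} Suppose that a labeling $\psi$ satisfies every edge. Take all the sets in the clouds of the pairs $(v,\psi(v))$, which is $Bm$ sets in total. In any trial, the pair $(v_i,\psi(v_i))$ is active for $i=\phi(\psi(w))$. Hence these sets cover every element.

\paragraph{Soundness.} Suppose that the value is at most $(\log N)^{-3}$. Before the trials, fix a collection $\cC$ of at most $\Gamma Bm$ of the sets.

\begin{lemma}
\label{lem:trial}
For large $N$, and conditioned on any outcome of the earlier trials, a trial creates an element that lies in no set of $\cC$ with probability at least $\frac\delta4\,n^{-(1-\delta)/2}$.
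\end{lemma}

\begin{proof}
Let $x(v,a)$ be the fraction of the cloud of $(v,a)$ that belongs to $\cC$. Put $y(v,a)=x(v,a)$ if $x(v,a)\le1-\delta$, and $y(v,a)=1$ otherwise. Then $y\le x/(1-\delta)$.

Fix the active pairs, and suppose that none of them has $y=1$. The chosen sets avoid $\cC$ with probability $\prod(1-y(v,a))$, where the product is over the active pairs. Conditioned on this event, the choices are independent, and each is uniform among at least $\delta B$ sets. Each earlier element lies in at most $q|\Sigma|$ sets, so at most $n(q|\Sigma|)^2$ pairs of sets intersect. The conditional probability of choosing such a pair is at most $n(q|\Sigma|)^2/(\delta B)^2\le\frac14$. The probability in the lemma is therefore at least $p/2$, where
\[
p=\E\prod_{(v,a)\text{ active}}(1-y(v,a)).
\]

To estimate $p$, form random lists $L(v)$ by including each label $a$ independently with probability $y(v,a)$. Then $p$ is the probability that no active pair $(v,a)$ has $a\in L(v)$. Let $S=\sum_{i=1}^q|L(v_i)|$ and $S_0=q\Gamma/(1-\delta)^2$. Each $e_i$ is a uniformly random edge, so
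\[
\E S=q\sum_{v,a}\frac{\deg(v)}{m}\,y(v,a)\le\frac{q\Gamma}{1-\delta}.
\]
By Markov's inequality, $\Pr[S\le S_0]\ge\delta$.

Say that positions $i\ne j$ \emph{collide} if $\pi_{e_i}(L(v_i))$ and $\pi_{e_j}(L(v_j))$ intersect. Consider the following random labeling. Each left vertex takes a random label from its list. Independently, each right vertex picks a random incident edge and takes the projection of a random label from the list at the other endpoint. Undefined labels are chosen arbitrarily. For any fixed $i\ne j$, the expected fraction of satisfied edges is at least
\[
S_0^{-2}\cdot\Pr[S\le S_0\text{ and }i,j\text{ collide}].
\]
Hence the probability that $S\le S_0$ and some two positions collide is at most $q^2S_0^2(\log N)^{-3}$. As $S_0=O(\log N)$, this is at most $\delta/2$ for large $N$.

With probability at least $\delta/2$, then, $S\le S_0$ and there is no collision. In that case the lists have at most $S_0$ distinct projections, and each projection $\beta$ comes from a single position $i(\beta)$. No active pair is listed if $\phi(\beta)\ne i(\beta)$ for all these $\beta$. Consequently,
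\[
p\ge\frac\delta2\left(1-\frac1q\right)^{S_0}\ge\frac\delta2\,e^{-S_0/(q-1)}\ge\frac\delta2\,e^{-\Gamma/(1-\delta)^3}=\frac\delta2\,n^{-(1-\delta)/2}.\qedhere
\]
\end{proof}

By Lemma~\ref{lem:trial}, the collection $\cC$ covers all the elements with probability at most $\exp(-\frac\delta4n^{(1+\delta)/2})\le\exp(-\frac\delta4N^4\sqrt n)$. The total number of sets is $Bm|\Sigma|=O(N^3\sqrt n)$. A union bound over all collections shows that, with probability $1-o(1)$, there is no cover of size at most $\Gamma Bm$.

An approximation algorithm with factor $\Gamma$ would thus distinguish the two cases of Theorem~\ref{thm:ds} in randomized polynomial time. Taking $\delta$ small enough in terms of $\epsilon$ completes the proof of Theorem~\ref{thm:simple}.\qed

\begin{thebibliography}{BMS$^+$22}

\bibitem[AHK96]{AHK96} R. Aharoni, R. Holzman, and M. Krivelevich. On a theorem of Lov\'{a}sz on covers in $r$-partite hypergraphs. \emph{Combinatorica}, 16:149--174, 1996.

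\bibitem[AZ20]{AZ20} R. Aharoni and S. Zerbib. A generalization of Tuza's conjecture. \emph{J. Graph Theory}, 94:445--462, 2020. arXiv:1611.07497.

\bibitem[BK16]{BK16} J. D. Baron and J. Kahn. Tuza's conjecture is asymptotically tight for dense graphs. \emph{Combin. Probab. Comput.}, 25:645--667, 2016.

\bibitem[BMS15]{BMS15} J. Balogh, R. Morris, and W. Samotij. Independent sets in hypergraphs. \emph{J. Amer. Math. Soc.}, 28:669--709, 2015.

\bibitem[BMS$^+$22]{BMSSZ22} A. Basit, D. McGinnis, H. Simmons, M. Sinnwell, and S. Zerbib. Improved bounds on a generalization of Tuza's conjecture. \emph{Electron. J. Combin.}, 29:P4.14, 2022.

\bibitem[BS18]{B7S18} J. Balogh and J. Solymosi. On the number of points in general position in the plane. \emph{Discrete Analysis}, 2018:16, 2018.

\bibitem[CKL22]{CKL22} V. Cohen-Addad, Karthik C. S., and E. Lee. Johnson Coverage Hypothesis: Inapproximability of $k$-means and $k$-median in $\ell_p$-metrics. In \emph{SODA}, pages 1493--1530, 2022. arXiv:2111.10912.

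\bibitem[DS14]{DS14} I. Dinur and D. Steurer. Analytical approach to parallel repetition. In \emph{STOC}, 2014. arXiv:1305.1979.

\bibitem[Fei98]{Fei98} U. Feige. A threshold of $\ln n$ for approximating set cover. \emph{J. ACM}, 45:634--652, 1998.

\bibitem[FR85]{FR85} P. Frankl and V. R\"{o}dl. Lower bounds for Tur\'{a}n's problem. \emph{Graphs Combin.}, 1:213--216, 1985.

\bibitem[GS25]{GS25} V. Guruswami and S. Sandeep. Approximate hypergraph vertex cover and generalized Tuza's conjecture. \emph{SIAM J. Discrete Math.}, 39:1312--1334, 2025. We refer to the version arXiv:2008.07344.

\bibitem[Hax99]{Hax99} P. E. Haxell. Packing and covering triangles in graphs. \emph{Discrete Math.}, 195:251--254, 1999.

\bibitem[Hoe63]{Hoe63} W. Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.}, 58:13--30, 1963.

\bibitem[KAR00]{KAR00} V. S. A. Kumar, S. Arya, and H. Ramesh. Hardness of set cover with intersection 1. In \emph{ICALP}, 2000.

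\bibitem[Kri95]{Kri95} M. Krivelevich. On a conjecture of Tuza about packing and covering of triangles. \emph{Discrete Math.}, 142:281--286, 1995.

\bibitem[KSV03]{KSV03} M. Krivelevich, B. Sudakov, and V. H. Vu. Covering codes with improved density. \emph{IEEE Trans. Inform. Theory}, 49:1812--1815, 2003.

\bibitem[Lov75]{Lov75} L. Lov\'{a}sz. On the ratio of optimal integral and fractional covers. \emph{Discrete Math.}, 13:383--390, 1975.

\bibitem[Mos15]{Mos15} D. Moshkovitz. The projection games conjecture and the NP-hardness of $\ln n$-approximating set-cover. \emph{Theory of Computing}, 11:221--235, 2015.

\bibitem[Pik25]{Pik25} O. Pikhurko. Constructions of Tur\'{a}n systems that are tight up to a multiplicative constant. \emph{Adv. Math.}, 464, 2025.

\bibitem[R\"{o}d85]{Rod85} V. R\"{o}dl. On a packing and covering problem. \emph{European J. Combin.}, 6:69--78, 1985.

\bibitem[ST15]{ST15} D. Saxton and A. Thomason. Hypergraph containers. \emph{Invent. Math.}, 201:925--992, 2015.

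\bibitem[Tuz90]{Tuza90} Z. Tuza. A conjecture on triangles of graphs. \emph{Graphs Combin.}, 6:373--380, 1990.

\bibitem[Wan26a]{Wang26a} S. Wang. A tight fractional version of generalized Tuza's conjecture. arXiv:2609.35836, 2026.

\bibitem[Wan26b]{Wang26b} S. Wang. A bound below 2.8 for Tuza's conjecture. arXiv:2609.13831, 2026.

\end{thebibliography}
\end{document}
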